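\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\CYB}{\operatorname{CYB}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\End}{\operatorname{End}}
\begin{document}
\title{Classification of quantum current algebras up to twisting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple complex finite-dimensional Lie algebra. We classify up to
twisting all Hopf algebras over $\C[[\hbar]]$ which deform $U(\g[u])$. They form
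four families, represented by the undeformed algebra, the Yangians, the algebras
$U_q(\g[u])$, and the quantizations of explicit $r$-matrices with a quadratic
numerator. More generally, for a smooth affine curve $X$ we show that quasi-Hopf
deformations of $U(\g\otimes\C[X])$ are classified by formal vector fields on $X$,
and we determine which vector fields come from Hopf algebras. Non-zero ones occur
only in genus zero and, for $\g=\mathfrak{sl}_N$, in genus one. Over a smooth affine
variety of dimension at least two, every Hopf deformation is a twist of the trivial one.
\end{abstract}
\maketitle

\section{Introduction}
Let $\g$ be a simple complex finite-dimensional Lie algebra and let
$\OO=\C[[\hbar]]$. A \emph{quantum group deforming} a Lie algebra $P$ is a
topologically free Hopf algebra $A$ over $\OO$ with $A/\hbar A\cong U(P)$.
The Lie bialgebra structures on $\g[u]$ were studied in \cite{PS,MSZ} as a
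preparation for classifying the quantum groups which deform $\g[u]$. Here we carry
out this classification up to twisting. We do so for $\g[u]$ and for the current
algebra of any smooth affine variety of positive dimension.

We also use \emph{quasi-Hopf deformations} of $U(P)$, in which the coproduct is
coassociative up to an associator $\Phi\equiv1\pmod\hbar$. An element
$F\in1+\hbar A\otimes A$ with
$(\varepsilon\otimes\mathrm{id})F=(\mathrm{id}\otimes\varepsilon)F=1$ defines a new
deformation $A^F$, with coproduct $F\Delta F^{-1}$ \cite{D2}. We call $A$ and $A'$
\emph{twist equivalent} if $A'\cong A^F$ for some $F$. If both are Hopf algebras,
then $F$ is a quantum twist in the usual sense.

Let us recall what is known. By the work of Montaner, Stolin and Zelmanov
\cite{MSZ}, a Lie bialgebra structure on $\g[u]$ is given by a solution
$s(v)\Omega/(u-v)+p(u,v)$ of the classical Yang--Baxter equation (CYBE). Here
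$\Omega$ is the Casimir element, $s$ and $p$ are polynomials, and $\deg s\le2$.
The polynomials $s=0,1,v,v^2$ give the four classes considered in \cite{PS}, and $s$
may also have two distinct roots. Pop and Stolin \cite{PS} list the solutions with
$s=v$. The structures on $\g[[u]]$ are classified in \cite{AMSZ}. On the quantum
side, $s=1$ is quantized by the Yangian \cite{D1} and $s=v$ by Tolstoy's algebra
$U_q(\g[u])$, see \cite{T} and \cite[Section 3]{PS}. The Yangian is the only
\emph{graded} quantization of its classical limit \cite{D1,GWX}. For $\g$ itself,
the deformations are classified up to twisting by Drinfeld \cite{D2}, and the
Lie bialgebra structures over $\C((\hbar))$ are studied in \cite{KKPS}.

By the Etingof--Kazhdan theorem, quantum groups correspond to Lie bialgebras over
$\OO$. The classification over $\C$ does not describe these, for three reasons.
The degree in $u$ may grow with the order in $\hbar$, so that even elliptic solutions
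occur. The pole of the $r$-matrix may first appear at a high order in $\hbar$, after
regular terms. Finally, the numerator need not have roots in $\OO$.
The answer is as follows.

\begin{thm}\label{line}
Every quantum group deforming $\g[u]$ is twist equivalent to exactly one of the
following Hopf algebras.

\textbf{Case 1.} The undeformed algebra $U(\g[u])[[\hbar]]$.

\textbf{Case 2.} The Yangian with parameter $\hbar^k$, where $k\ge1$.

\textbf{Case 3.} The algebra $U_q(\g[u])$ with $q=\exp t$, where $0\ne t\in\hbar\OO$.

\textbf{Case 4.} The Etingof--Kazhdan quantization of the co-bracket given by
\[
\hbar^k\Bigl(\frac{uv-e}{u-v}\,\Omega+\tau_e\Bigr),\qquad k\ge1,\quad e\in\OO,
\]
where $\tau_e$ is the constant tensor \eqref{tau}.
\end{thm}

This is a consequence of two results on curves. Let $X$ be a smooth connected affine
curve, $\overline X$ its smooth compactification, $R=\C[X]$ and $P=\g\otimes R$.
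To every $\theta\in\hbar\Vect(X)[[\hbar]]$ we attach a quasi-Hopf deformation
$A_\theta$ of $U(P)$, with $A_0=U(P)[[\hbar]]$.

\begin{thm}\label{quasi}
Every quasi-Hopf deformation of $U(P)$ is twist equivalent to some $A_\theta$.
The algebras $A_\theta$ and $A_{\theta'}$ are twist equivalent if and only if
$\theta$ and $\theta'$ are conjugate under $\operatorname{Aut}_{\OO}R[[\hbar]]$.
\end{thm}

\begin{thm}\label{hopf}
Let $\theta=\hbar^k\vartheta$, where $k\ge1$ and $\vartheta_0=\vartheta\bmod\hbar$
is non-zero. Then $A_\theta$ is twist equivalent to a Hopf algebra if and only if
the following conditions hold:

(a) $\vartheta_0$ is regular on $\overline X$; in particular, the genus of
$\overline X$ is at most one.

(b) The differential $1/\vartheta$ has zero residue at every point
$p\in\overline X\setminus X$ with $\vartheta_0(p)\ne0$.

(c) If the genus is one, then $\g\cong\mathfrak{sl}_N$ for some $N$.
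\end{thm}

Thus in genus at least two all quantum groups are twists of the undeformed algebra,
although there are many quasi-Hopf deformations. The latter include quantizations
of the quasi-Lie bialgebras which Drinfeld attached to a curve with a differential
\cite{D2}; see also \cite{ER}. For Hopf algebras the same rigidity holds in higher
dimension.

\begin{thm}\label{higher}
Let $X$ be a smooth connected affine variety with $\dim X\ge2$. Then every quantum
group deforming $\g\otimes\C[X]$ is twist equivalent to the undeformed algebra.
\end{thm}

The passage from Lie bialgebras to Hopf algebras rests on the quantization theorems
of Etingof--Kazhdan \cite{EK2} and Enriquez--Halbout \cite{EH}; the compatibility
with twists goes back to Halbout \cite{H}. The computations of Section 2 use the
usual decomposition under the subalgebra $\g$, as in \cite{BM,MSZ}. The main work is
in Section 3. There we show that the norm of an $r$-matrix is a first integral of the
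vector field, and we read off (a) and (b) from this function at the punctures. We
also construct an $r$-matrix over $\OO$ for every quadratic numerator.

We do not list the individual twists within a class. That problem contains the
classification of quasi-Frobenius subalgebras. Nor do we give generators and
relations in Case 4; see however Remark \ref{dual}.

\section{Lie bialgebra structures associated with vector fields}
In this section $X$ is a smooth connected affine variety of positive dimension,
$R=\C[X]$ and $P=\g\otimes R$. Tensor products over $\OO$ are $\hbar$-adically
completed. We denote the Killing form by $\kappa$ and use it to identify
$\g\otimes\g$ with $\End\g$, so that $\Omega$ becomes the identity. The space
$\operatorname{Hom}_\g(\g\otimes\g,\g)$ is spanned by the bracket and, when
$\g=\mathfrak{sl}_N$ with $N\ge3$, by $x\circ y=xy+yx-\frac2N\operatorname{tr}(xy)$.
For other $\g$ the terms containing $\circ$ are to be omitted.

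\begin{lem}\label{rigid}
If $L$ is a topologically free Lie algebra over $\OO$ with $L/\hbar L\cong P$, then
$L\cong P[[\hbar]]$. If $X$ is a curve, then $H^2(P,P)=0$.
\end{lem}
\begin{proof}
The $\g$-modules $P$ and $\End P=\End\g\otimes\End R$ are sums of finite-dimensional
ones. By Whitehead's lemmas, $\g$ lifts to $L$ and $L\cong\g\otimes R[[\hbar]]$ as a
$\g$-module. Therefore
\[
[x\otimes a,y\otimes b]=[x,y]\otimes m(a,b)+(x\circ y)\otimes n(a,b),
\]
where $m$ is symmetric, $n$ is skew, $m(a,b)\equiv ab$ and $n\equiv0\pmod\hbar$.

Suppose that $n\ne0$, and let $\{\,,\}$ be its first non-zero coefficient. The
automorphism $x\mapsto-x^T$ changes the sign of $n$. Hence the terms of the Jacobi
identity which are linear in $n$ vanish separately. Evaluate them on $h\otimes a$,
$e_{12}\otimes b$, $e_{23}\otimes c$, where $h=\operatorname{diag}(h_i)$ is traceless.
The lowest order in $\hbar$ gives
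\[
h_1(D_a+D_c)-h_2(D_b+D_c)+h_3(D_a+D_b)=0,\qquad D_c=\{ab,c\}-a\{b,c\}-b\{a,c\},
\]
where $D_a$ and $D_b$ are obtained by cyclic permutation. The coefficients of
$h_1,h_2,h_3$ must be equal. The first and third give $D_b=D_c$, hence
$D_a=D_b=D_c$ by symmetry. The second then gives $D_c=0$. Thus $\{\,,\}$ is a
non-zero skew biderivation, which is impossible on a curve.

In higher dimension, apply the Jacobi identity to $x\otimes a$, $x\otimes b$,
$z\otimes c$, where $x=e_{11}-e_{22}$ and $z=e_{11}-e_{33}$. The elements
$(x\circ x)\circ z$ and $(x\circ z)\circ x$ are linearly independent, so
$n(n(a,b),c)=0$ and $\{\{a,b\},c\}=0$. Replacing $b$ by $b^2$ and $c$ by $a$, we get
$\{a,b\}^2=0$, again a contradiction.

So $n=0$. The Jacobi identity for $E\otimes a$, $F\otimes b$, $E\otimes c$, where
$E,F$ belong to an $\mathfrak{sl}_2$-triple, now says that $m$ is associative.
Commutative deformations of a smooth algebra are trivial, which proves the first
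claim. For a curve the argument also works over $\C[\hbar]/(\hbar^2)$, and this proves
the second.
\end{proof}

We regard $P^{\otimes j}$ as the space of regular functions $X^j\to\g^{\otimes j}$.
Evaluation at $j$ distinct points maps $P$ onto $\g\times\dots\times\g$. Hence
\begin{equation}\label{noinv}
\text{every $P$-invariant rational function $X^j\to\g^{\otimes j}$, $j\ge1$, is zero.}
\end{equation}
For $a\in R$ we write $a_1=a\otimes1$ and $a_2=1\otimes a$, and we use the same
subscripts for vector fields.

\begin{defn}
A \emph{kernel} is a function $r=f\Omega+t$ with $r^{21}=-r$, where $t\in P\otimes P$
and $f$ is a rational function on $X\times X$ such that $(a_1-a_2)f$ is regular for
all $a\in R$. Its \emph{residue} is the vector field which sends $a$ to the
restriction of $(a_1-a_2)f$ to the diagonal. We put
$\delta_r(p)=[r,p\otimes1+1\otimes p]$ for $p\in P$.
\end{defn}

If $\dim X\ge2$, then $f$ is regular, because the diagonal has codimension at least
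two. If $X$ is a curve, then $f$ has at most a simple pole on the diagonal, and $r$ is
regular if and only if its residue is zero. Since $X\times X$ is affine, every vector
field $\theta$ on a curve is the residue of a kernel $r_\theta$. We choose $r_\theta$
to depend linearly on $\theta$.

\begin{lem}\label{cocycle}
The map $r\mapsto\delta_r$ is a bijection from kernels to $1$-cocycles
$P\to P\wedge P$. For a curve, the residue identifies $H^1(P,P\wedge P)$ with
$\Vect(X)$.
\end{lem}
\begin{proof}
Injectivity follows from \eqref{noinv}. Let $\delta$ be a cocycle. After subtracting
a coboundary we may assume that $\delta(\g)=0$. Then $\delta$ is $\g$-equivariant, so
\[
\delta(x\otimes a)=D(a)\ad x+D'(a)\,d_x,\qquad d_x(z)=x\circ z,
\]
with $D(a),D'(a)\in R\otimes R$ and $D(1)=D'(1)=0$. The element $x\otimes a$ acts on
an $\End\g$-valued function $w$ by $a_1(\ad x)w-a_2w(\ad x)$.

For diagonal $x,y$, the cocycle identity for $x\otimes a$ and $y\otimes a$ reads
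\[
(a_1-a_2)D'(a)\bigl((\ad x)d_y-(\ad y)d_x\bigr)=0.
\]
The last factor multiplies $e_{12}$ by $2(x_{11}y_{22}-x_{22}y_{11})$, so $D'=0$.
Next take $x\otimes a$ and $y\otimes b$ with $\ad x\ad y$ and $\ad y\ad x$ linearly
independent. We obtain
\[
D(ab)=a_1D(b)+b_2D(a)=a_2D(b)+b_1D(a).
\]
Thus $(a_1-a_2)D(b)=(b_1-b_2)D(a)$, and $D(a)=-(a_1-a_2)f$ for a rational function
$f$. This means that $\delta=\delta_r$ for $r=f\Omega$. Finally, $r+r^{21}$ is
invariant, hence zero.
\end{proof}

From now on, kernels are power series in $\hbar$, and those defining co-brackets
have zero constant term. Put
$\CYB(r)=[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]$.
Its polar part along the first diagonal is a multiple of
$[\Omega^{12},r^{13}+r^{23}]$ restricted to that diagonal, which is zero. The other
two diagonals are treated in the same way, using $r^{21}=-r$. Hence
\begin{equation}\label{regular}
\CYB(r)\ \text{is regular.}
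\end{equation}
The usual identities for coboundary structures \cite{D2} therefore show that
$\delta_r$ and $\CYB(r)$ define a quasi-Lie bialgebra structure on $P[[\hbar]]$.
Twisting it by $t\in\hbar(P\wedge P)[[\hbar]]$ replaces $r$ by $r+t$.
By \eqref{noinv}, $\delta_r$ satisfies the co-Jacobi identity if and only if
$\CYB(r)=0$.

An $\OO$-linear automorphism $\gamma$ of $P[[\hbar]]$ induces an automorphism
$\bar\gamma$ of the centroid $R[[\hbar]]$. It is the composition of $\bar\gamma$ with
an $R[[\hbar]]$-linear automorphism, and the latter preserves $\Omega$ on the
diagonal. So $\gamma$ takes a kernel with residue $\theta$ to a kernel with residue
$\bar\gamma\theta$.

\section{Solutions of the CYBE with a prescribed residue}
In this section $X$ is a curve and $\theta=\hbar^k\vartheta$ is as in Theorem
\ref{hopf}. We prove the following classical statement.

\begin{thm}\label{classical}
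There is a kernel $r\equiv0\pmod\hbar$ with residue $\theta$ and $\CYB(r)=0$ if and
only if conditions (a), (b), (c) of Theorem \ref{hopf} hold.
\end{thm}

Note that $r$ need not be divisible by $\hbar^k$, so we cannot reduce $\hbar^{-k}r$
modulo $\hbar$. We work instead with a scalar function attached to $r$. The next
lemma is a form of the fact that nondegenerate solutions depend on the difference of
the spectral parameters, due to Belavin and Drinfeld \cite{BD2}.

\begin{lem}\label{integral}
Let $r$ be a solution with residue $\theta$, and let
$\rho=(\kappa\otimes\kappa)(r,r)$. Then $(\vartheta_1+\vartheta_2)\rho=0$.
The coefficients of $\rho$ are regular off the diagonal, and at least one of them has
a double pole on it.
\end{lem}
\begin{proof}
Let $\mu$ denote the bracket. In any Lie bialgebra, $\mathfrak d=\mu\circ\delta$ is a
derivation of both the bracket and the co-bracket \cite[Section 1.3]{EK3}. For
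$r=f\Omega+t$ we have
\[
\delta_r(x\otimes a)=(a_1-a_2)f\,[\Omega,x\otimes1]+\delta_t(x\otimes a).
\]
The Casimir element acts on $\g$ as the identity, so
$\mathfrak d=-\theta+\ad\mu(t)$. Since $\mathfrak d$ preserves $\delta_r$, the
function $(\mathfrak d\otimes1+1\otimes\mathfrak d)r$ is invariant, hence zero by
\eqref{noinv}. The form $\kappa$ is $\ad$-invariant, and therefore
$(\theta_1+\theta_2)\rho=0$. Finally, $\rho-(\dim\g)f^2$ has at most a simple pole on
the diagonal.
\end{proof}

Let $p\in\overline X\setminus X$, and let $x$ be a local parameter at $p$. Expand
$\omega=1/\vartheta$ in $\C((x))[[\hbar]]\,dx$, and let $\omega_0=1/\vartheta_0$.
For $\xi\in\C((x))\partial_x$, the automorphism $\exp(\hbar^n\xi)$ changes $\omega$
by $\hbar^nd(\iota_\xi\omega_0)$ modulo $\hbar^{n+1}$, and it preserves residues.
The function $\iota_\xi\omega_0$ is arbitrary. So a convergent product of such
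automorphisms brings $\omega$ to the form
\begin{equation}\label{normal}
\omega=\omega_0+c\,\frac{dx}{x},\qquad c\in\hbar\OO.
\end{equation}

\begin{lem}\label{local}
If there is a solution with residue $\theta$, then (a) and (b) hold.
\end{lem}
\begin{proof}
Suppose that $\omega_0$ is regular at $p\in\overline X\setminus X$. Choose $x$ so
that $\omega_0=x^mdx$, $m\ge0$. We have to prove that $m=0$ and $c=0$.

Put $B_0=\C[[x,y]][x^{-1},y^{-1}]$ and $B=B_0[(x-y)^{-1}]$. The expansion of $\rho$ at
$(p,p)$ lies in $B[[\hbar]]$ but not in $B_0[[\hbar]]$. The automorphisms used in
\eqref{normal}, applied to both variables, preserve these two rings. Hence we may
assume \eqref{normal}.

Every element of $B$ is a series of homogeneous rational functions, with a common
denominator which is a power of $xy(x-y)$. Let
\[
D=x^{-m}\partial_x+y^{-m}\partial_y,\qquad
D'=x^{-2m-1}\partial_x+y^{-2m-1}\partial_y,\qquad z=x^{m+1}-y^{m+1}.
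\]
The curves $z=\mathrm{const}\ne0$ are irreducible. Therefore a homogeneous rational
function killed by $D$ is a multiple of an integer power of $z$. Since $D$ is
homogeneous, its kernel in $B$ consists of Laurent series in $z$.

Assume that $c=c_l\hbar^l+\cdots$ with $c_l\ne0$. Then
$\vartheta_1+\vartheta_2=D-c_l\hbar^lD'+O(\hbar^{l+1})$. Write
$\rho=\sum\hbar^j\rho_j$, and let $\rho_n$ be the first non-constant coefficient.
Lemma \ref{integral} gives
\[
D\rho_n=0,\qquad D\rho_{n+l}=c_lD'\rho_n.
\]
The series $\rho_n$ contains a term $z^\nu$ with $\nu\ne0$, and
\[
D'z^\nu=\nu(m+1)z^{\nu-1}\bigl(x^{-m-1}-y^{-m-1}\bigr).
\]
Take the corresponding homogeneous component of $\rho_{n+l}$ and divide it by a
suitable multiple of $z^{\nu-1}$. We get a rational function $g$ with
$Dg=x^{-m-1}-y^{-m-1}$. On a general curve $z=\mathrm{const}$, the form dual to $D$ is
$x^mdx=y^mdy$. Thus $dg=dx/x-dy/y$ on this curve. But this form has residue $1$ at the
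points where $x=0$, a contradiction. Hence $c=0$.

Now $\vartheta_1+\vartheta_2=D$, so every $\rho_j$ is a Laurent series in $z$. One of
them is not in $B_0$, and it must contain a negative power of $z$. Then $z$ divides a
power of $xy(x-y)$, which forces $m=0$.
\end{proof}

\begin{lem}\label{glue}
Assume (a) and (b). Then $\operatorname{Spf}R[[\hbar]]$ is an open part of a flat formal
deformation $\mathcal C$ of $\overline X$, and $\vartheta$ extends to a global vector
field on $\mathcal C$. In genus zero, let $u$ be a coordinate on $\overline X$ which is
regular on $X$. Then $\vartheta$ is conjugate to $s(u)\partial_u$ for some
$s\in\OO[u]$ of degree at most two.
\end{lem}
\begin{proof}
Consider the normal form \eqref{normal} at a puncture $p$. If $\vartheta_0(p)\ne0$,
then $c=0$ by (b). If $\vartheta_0(p)=0$, then $\vartheta_0(x)/x$ is regular and
$\vartheta=(1+c\,\vartheta_0(x)/x)^{-1}\vartheta_0$. In both cases the normal form of
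$\vartheta$ preserves $\C[[x]][[\hbar]]$. Returning to the original coordinate, we get
a $\vartheta$-stable subring $S_p\subset\C((x))[[\hbar]]$. It is the image of
$\C[[x]][[\hbar]]$ under an automorphism which is trivial modulo $\hbar$.

For an open $V\subset\overline X$, let $\mathcal O_{\mathcal C}(V)$ consist of the
elements of $\C[V\cap X][[\hbar]]$ whose expansion at each $p\in V\setminus X$ lies in
$S_p$. If $V$ is affine, polar parts at these points can be prescribed arbitrarily.
So every function on $V$ lifts to $\mathcal O_{\mathcal C}(V)$, order by order in
$\hbar$. The kernel of reduction is $\hbar\mathcal O_{\mathcal C}(V)$. Thus
$\mathcal O_{\mathcal C}$ is a flat deformation of the structure sheaf, and
$\vartheta$ acts on it. The last statement follows because $\mathbb P^1$ has only
trivial deformations.
\end{proof}

Let us now construct solutions in genus zero. For a scalar function $f(u,v)$ and
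$\tau\in\g\wedge\g$, the invariance of $\Omega$ gives
\begin{equation}\label{split}
\CYB(f\Omega+\tau)=(f_{12}f_{13}-f_{12}f_{23}+f_{13}f_{23})
[\Omega^{12},\Omega^{13}]+\CYB(\tau),
\end{equation}
where $f_{ij}=f(u_i,u_j)$. Let $\sigma\in\g\wedge\g$ be the operator equal to $1$ on
positive root spaces, $-1$ on negative ones and $0$ on the Cartan subalgebra. Since
$(\Omega+\sigma)/2$ is the standard solution of the CYBE, we have
$\CYB(\sigma)=-[\Omega^{12},\Omega^{13}]$. We shall need a tensor with
$\CYB(\tau)=e\CYB(\sigma)$ for any $e\in\OO$. The obvious choice $\sqrt e\,\sigma$ is
not defined over $\OO$, and we replace it using Kostant's cascade \cite{K}.

Put $\g_1=\g$. Given a simple subalgebra $\g_i$ with highest root $\beta_i$, the roots
of $\g_i$ orthogonal to $\beta_i$ generate a semisimple subalgebra. Add its simple
ideals to the list and continue. Let
$\mathfrak s_i=\langle E_i,H_i,F_i\rangle$ be the $\mathfrak{sl}_2$-subalgebra of the
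root $\beta_i$. These subalgebras commute with each other. As an
$\mathfrak s_i$-module, $\g_i$ is the sum of $\mathfrak s_i$, of two-dimensional
modules and of trivial modules. Let $\Pi_i\in\End\g$ be equal to $\frac12$, $1$ and
$0$ on these three parts respectively, and to $0$ on $\g_i^\perp$. Define
\begin{equation}\label{tau}
\tau_e=\sum_i\ad(E_i+eF_i)\,\Pi_i .
\end{equation}
The tensor $\tau_0$ is an $r$-matrix of the kind which underlies chains of Jordanian
twists \cite{KLO}.

\begin{lem}\label{quadratic}
We have $\tau_e\in\g\wedge\g$ and $\CYB(\tau_e)=-e[\Omega^{12},\Omega^{13}]$.
For any $s=a+bu+cu^2\in\OO[u]$, the kernel
\[
\frac{a+\frac b2(u+v)+cuv}{u-v}\,\Omega+\tau_{b^2/4-ac}
\]
has residue $s(u)\partial_u$ and satisfies the CYBE.
\end{lem}
\begin{proof}
The operator $\Pi_i$ is symmetric and commutes with every $\ad\mathfrak s_j$. Indeed,
$\mathfrak s_j$ either equals $\mathfrak s_i$, or lies in $\g_i$ and commutes with
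$\mathfrak s_i$, or commutes with all of $\g_i$. So
$(x_i)\mapsto\sum\ad(x_i)\Pi_i$ is an equivariant map
$\bigoplus\mathfrak s_i\to\g\wedge\g$.

For each positive root there is exactly one $i$ such that it is a root of $\g_i$ not
orthogonal to $\beta_i$. Its value on $H_i$ is $2$ if it equals $\beta_i$, and $1$
otherwise. Hence $\sum\ad(H_i)\Pi_i=\sigma$. For $\lambda\in\C^*$, the element
$E_i+\lambda^2F_i$ is conjugate to $\lambda H_i$ in $\mathfrak s_i$. Thus
$\tau_{\lambda^2}$ is conjugate to $\lambda\sigma$. As $\CYB(\sigma)$ is invariant, we
get $\CYB(\tau_{\lambda^2})=\lambda^2\CYB(\sigma)$. This is a polynomial identity in
$e=\lambda^2$, so it holds for all $e$.

Let $f$ be the coefficient of $\Omega$ in the statement. It is skew, and its only pole
on $\mathbb P^1\times\mathbb P^1$ is a simple pole on the diagonal. The scalar factor
in \eqref{split} therefore has no poles on $(\mathbb P^1)^3$ and is constant. Its value
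at $u_1=\infty$ is $b^2/4-ac$. The claim follows from \eqref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
Conditions (a) and (b) are necessary by Lemma \ref{local}. Assume them from now on.
In genus zero, Lemmas \ref{glue} and \ref{quadratic} give a solution with residue
$\vartheta$, and we multiply it by $\hbar^k$. In genus one, the curve $\mathcal C$ of
Lemma \ref{glue} is the formal completion of an elliptic curve over $\OO$, and
$\vartheta$ is a nowhere vanishing invariant vector field on it.

Suppose that $\g=\mathfrak{sl}_N$. We use the geometric construction of elliptic
solutions \cite{Ch,BG}. Take a stable bundle of rank $N$ and degree one on
$\overline X$, and lift it to a bundle $\mathcal V$ on $\mathcal C$. The sheaf
$\mathcal A$ of its traceless endomorphisms has no cohomology. The same is then true
for $\mathcal A\boxtimes\mathcal A$. So this sheaf has a unique section $r$ with a
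simple pole on the diagonal and residue $\vartheta\,\Omega$, and $r$ is skew by
uniqueness. As in \eqref{regular}, $\CYB(r)$ has no poles. It is a global section of
$\mathcal A^{\boxtimes3}$, hence zero.

The group $\operatorname{Pic}X$ is divisible, and bundles on $X$ are determined by
their rank and determinant. So the reduction of $\mathcal V$ is, over $X$, a sum of $N$
copies of one line bundle. Projective modules lift uniquely to $R[[\hbar]]$, and
therefore the sections of $\mathcal A$ over $X$ form the Lie algebra $P[[\hbar]]$.
Then $\hbar^kr$ is the required solution.

Conversely, suppose that a solution $r$ exists in genus one. Let $\wp$ be the
Weierstrass function of $(\mathcal C,\vartheta)$. The function
\[
\rho(x,y)-\hbar^{2k}(\dim\g)\,\wp(x-y)
\]
is killed by $\vartheta_1+\vartheta_2$ and has at most a simple pole on the diagonal.
Its first non-constant coefficient would be an elliptic function of $x-y$ with at most
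one simple pole. There is no such function, so the difference lies in $\OO$.

Choose a formal parameter $w$ at a point of $X$ with $\vartheta=\partial_w$. The
expansion of $\hbar^{-k}r$ is a solution of the form $\Omega/(w_1-w_2)$ plus a power
series, over the field $\C((\hbar))$. The algebraic closure of this field is
isomorphic to $\C$. Over $\C$, any such formal solution is equivalent to the expansion
of an elliptic, trigonometric or rational solution \cite{A,AMSZ}. The equivalence
consists of a scalar factor, a gauge transformation and a change of parameter. The
change of parameter is linear, since both residues are constant vector fields. Gauge
transformations do not change $\rho$. A Weierstrass function with non-zero
discriminant is not a rational function of $w$ or of an exponential. Hence our
solution is elliptic, and $\g\cong\mathfrak{sl}_N$ by \cite{BD1}.
\end{proof}

\section{Quantization and classification}
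An \emph{equivalence} $A\to A'$ is a pair $(i,F)$, where $i:A^F\to A'$ is an
isomorphism. We identify all deformations with $U(P)[[\hbar]]$ as modules, respecting
the unit and the counit. An equivalence is \emph{trivial modulo $\hbar^n$} if
$i\equiv\mathrm{id}$ and $F\equiv1\pmod{\hbar^n}$. For $g\in1+\hbar A$ with
$\varepsilon(g)=1$, the pair
$(\operatorname{Ad}g^{-1},(g\otimes g)\Delta(g)^{-1})$ is an \emph{inner} equivalence
$A\to A$. We use the following known results.

\begin{thm}[\cite{EK2,EH}]\label{functor}
Consider topologically free quasi-Lie bialgebras $(L,\delta,\varphi)$ over $\OO$ with
$\delta\equiv0\pmod\hbar$ and $\varphi\equiv0\pmod{\hbar^2}$.

(1) There is a functorial quasi-Hopf algebra $Q(L,\delta,\varphi)$, given by universal
power series in $\delta$ and $\varphi$. Its constant term is $U(L)$, and
$\Delta-\Delta^{op}$ equals $\delta$ on $L$ to first order.

(2) If $(\delta',\varphi')$ is the twist of $(\delta,\varphi)$ by
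$t\in\hbar L\wedge L$, then there is an equivalence
$Q(L,\delta,\varphi)\to Q(L,\delta',\varphi')$. It is given by universal power series
in $\delta,\varphi,t$ and is trivial for $t=0$.

(3) $Q(L,\delta,0)$ is twist equivalent to the Etingof--Kazhdan quantization of
$(L,\delta)$, which is a Hopf algebra. Every quantum group is the Etingof--Kazhdan
quantization of some $(L,\delta)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{higher}]
By Theorem \ref{functor}(3) and Lemmas \ref{rigid} and \ref{cocycle}, the quantum group
quantizes $(P[[\hbar]],\delta_r)$ for some kernel $r$ with $\CYB(r)=0$. This kernel is
regular, so the structure is a twist of the zero structure. Now apply Theorem
\ref{functor}(2).
\end{proof}

From now on $X$ is a curve. We define $A_\theta$ by applying $Q$ to the quasi-Lie
bialgebra of the kernel $r_\theta$. By Theorem \ref{functor}(2), any other kernel with
residue $\theta$ gives a twist equivalent algebra.

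Let $U=U(P)$. We recall the deformation complex of $U$ as a quasi-bialgebra \cite{SS}.
It is the total complex of the spaces $C^{p,q}$ of normalized maps
$U^{\otimes p}\to U^{\otimes q}$, $p\ge0$, $q\ge1$, with the Hochschild and
co-Hochschild differentials. If $A\equiv A'\pmod{\hbar^n}$, then the differences of the
products, coproducts and associators at order $n$ form a cocycle in
$C^{2,1}\oplus C^{1,2}\oplus C^{0,3}$. An equivalence which is trivial modulo $\hbar^n$
has a leading term in $C^{1,1}\oplus C^{0,2}$, and it changes this cocycle by the
coboundary of that term. The leading terms of inner equivalences are the coboundaries
of $C^{0,1}$.

\begin{lem}\label{complex}
The cohomology of this complex in each of the degrees $2$ and $3$ is $\Vect(X)$.
In degree $2$, a vector field $\xi$ is represented by the derivation of $U$ which it
induces. If $\theta'\equiv\theta+\hbar^n\xi\pmod{\hbar^{n+1}}$, then
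$A_{\theta'}\equiv A_\theta\pmod{\hbar^n}$ and the class of their difference is $\xi$.
\end{lem}
\begin{proof}
Write $c\in C^{p,q}$ as the convolution of a map $\tilde c$ with the map
\[
a_1\otimes\dots\otimes a_p\mapsto\Delta^{(q)}(a_1\cdots a_p)\in U^{\otimes q}.
\]
Since $U$ is cocommutative, $c\mapsto\tilde c$ identifies our complex with the standard
cochain complex of $U$ with coefficients in the reduced cobar complex of $U$, on which
$P$ acts by the adjoint action. By the Poincar\'e--Birkhoff--Witt theorem, this cobar
complex is, $P$-equivariantly, the sum of an acyclic complex and of
$\bigoplus_{q\ge1}\wedge^qP$ with zero differential. So the cohomology is
$\bigoplus_{q\ge1}H^p(P,\wedge^qP)$.

The groups with $p=0$ vanish by \eqref{noinv}, and $H^2(P,P)=0$ by Lemma \ref{rigid}.
A derivation of $P$ can be made to vanish on $\g$ by adding an inner one. It is then
$\g$-equivariant and comes from a derivation of $R$. Thus $H^1(P,P)=\Vect(X)$.
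Finally, $H^1(P,P\wedge P)=\Vect(X)$ by Lemma \ref{cocycle}, and the class in this
group is read off from $\Delta-\Delta^{op}$ on $P$. The last assertion follows from
Theorem \ref{functor}(1), since $\CYB(r_{\theta'})\equiv\CYB(r_\theta)$ modulo
$\hbar^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
Let $A$ be a quasi-Hopf deformation. Suppose that $A\equiv A_\theta\pmod{\hbar^n}$,
which holds for $n=1$ and $\theta=0$. By Lemma \ref{complex}, we can change $\theta$ at
order $n$ so that the difference becomes a coboundary. After an equivalence which is
trivial modulo $\hbar^n$, we then have $A\equiv A_\theta\pmod{\hbar^{n+1}}$. This
process converges and proves the first statement.

For $\gamma\in\operatorname{Aut}_\OO P[[\hbar]]$, the kernels $\gamma(r_\theta)$ and
$r_{\bar\gamma\theta}$ have the same residue. Theorem \ref{functor} therefore gives an
equivalence $E_\gamma:A_\theta\to A_{\bar\gamma\theta}$, which modulo $\hbar$ is induced
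by $\gamma$. In particular, conjugate vector fields give equivalent algebras. If
$\gamma=\exp(\hbar^n\xi)$, the two kernels agree modulo $\hbar^{n+1}$. In this case
$E_\gamma$ is trivial modulo $\hbar^n$, with leading term $\xi$.

Conversely, let $E:A_\theta\to A_{\theta'}$ be an equivalence. Modulo $\hbar$ it is
induced by an automorphism of $P$. Composing with the inverse of some $E_\gamma$ and
replacing $\theta$ by $\bar\gamma\theta$, we may assume that $E$ is trivial modulo
$\hbar$.

Suppose that $E$ is trivial modulo $\hbar^n$. Then the two algebras agree modulo
$\hbar^n$, and their difference at order $n$ is a coboundary. By Lemma \ref{complex},
$\theta\equiv\theta'\pmod{\hbar^{n+1}}$. So the algebras agree modulo $\hbar^{n+1}$, and
the leading term of $E$ is a cocycle. After composing with an inner equivalence, we may
assume that it is a vector field $\xi$. For $\gamma=\exp(\hbar^n\xi)$, the equivalence
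$E\circ E_\gamma^{-1}:A_{\bar\gamma\theta}\to A_{\theta'}$ is then trivial modulo
$\hbar^{n+1}$. The product of the automorphisms $\bar\gamma$ obtained in this way
converges and takes $\theta$ to $\theta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hopf}]
Suppose that $A_\theta$ is twist equivalent to a Hopf algebra. By Theorem
\ref{functor}(3) and Section 2, this Hopf algebra quantizes $\delta_r$ for a kernel
$r\equiv0\pmod\hbar$ with $\CYB(r)=0$. By Theorem \ref{quasi}, the residue of $r$ is
conjugate to $\theta$, and we may assume that it equals $\theta$. Conversely, the
Etingof--Kazhdan quantization of such a kernel is a Hopf algebra twist equivalent to
$A_\theta$. It remains to apply Theorem \ref{classical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
By Theorems \ref{quasi} and \ref{hopf} and Lemma \ref{glue}, every class is represented
by $\theta=0$ or by $\theta=\hbar^ks(u)\partial_u$, where $s\in\OO[u]$ has degree at most
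two and non-zero reduction $s_0$.

If $\deg s_0=0$, the coordinate $\int du/s$ reduces $s$ to $1$. If $\deg s_0=1$, we move
the root of $s$ given by Hensel's lemma to the origin. Then $s=bu+cu^2$ with $b$
invertible and $c\in\hbar\OO$, and the coordinate $u/(b+cu)$ reduces $s$ to $bu$. If
$\deg s_0=2$, an affine change reduces $s$ to $u^2-e$. We arrive at the list
\begin{equation}\label{list}
0,\qquad\hbar^k\partial_u,\qquad\hbar^kbu\,\partial_u\ \ (b\in\OO^*),\qquad
\hbar^k(u^2-e)\partial_u\ \ (e\in\OO).
\end{equation}

These fields are pairwise non-conjugate. Indeed, $k$ is an invariant. The algebra
$\C[u][[\hbar]]/(s)$ is free over $\OO$ of rank $\deg s_0$, and neither this algebra nor
the class of $s'(u)$ in it depends on the coordinate. The norm of this class is $b$ for
the third family and $-4e$ for the fourth.

The zero field gives Case 1, and the fourth family gives Case 4 by Lemma
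\ref{quadratic}. For the other two, note that the construction of $A_\theta$ commutes
with substitutions $\hbar\mapsto t(\hbar)\in\hbar\OO$. Also, the coefficient of $\hbar$
in $\theta$ is the residue of the classical limit. For the Yangian this residue is a
non-zero multiple of $\partial_u$. So the Yangian with parameter $\hbar^k$ has the
invariant $\hbar^k\partial_u$. For $U_q(\g[u])$ with $q=\exp\hbar$, the residue is a
non-zero multiple of $u\partial_u$ \cite[Theorem 3.1]{PS}. Its invariant is therefore
$\beta(\hbar)u\partial_u$, where $\beta(0)=0$ and $\beta'(0)\ne0$. For $q=\exp t$ it is
$\beta(t)u\partial_u$. Since $t\mapsto\beta(t)$ is a bijection of
$\hbar\OO\setminus\{0\}$, Case 3 gives each member of the third family exactly once.
\end{proof}

\begin{cor}
All quantizations of the Lie bialgebra structures on $\g[u]$ given by rational solutions
are twist equivalent to the Yangian. Every quantization of a structure given by a
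quasi-trigonometric solution is a twist of $U_q(\g[u])$ for a unique $q\in1+\hbar\OO$.
The structure given by $uv\Omega/(u-v)$ has infinitely many quantizations which are
pairwise not twist equivalent.
\end{cor}
\begin{proof}
The first two statements follow from \eqref{list} with $k=1$. For the third, take
\[
\hbar\Bigl(\frac{uv-\hbar^2e}{u-v}\,\Omega+\hbar\tau_e\Bigr),\qquad e\in\OO.
\]
These kernels satisfy the CYBE by \eqref{split} and Lemma \ref{quadratic}. They have the
same classical limit, and their residues are distinct members of \eqref{list}.
\end{proof}

\begin{rem}
Let $r(u-v)$ be a trigonometric or elliptic solution with polar part $\Omega/(u-v)$.
Then $\hbar^2r(\hbar u-\hbar v)$ is a kernel on the affine line with residue
$\hbar\partial_u$. So the corresponding quantum group is a twist of the Yangian. On the
other hand, $\theta=\hbar(u^2+\hbar u^3)\partial_u$ satisfies (a) but not (b). The
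algebra $A_\theta$ is then not twist equivalent to a Hopf algebra, although its
classical limit is a twist of a Lie bialgebra.
\end{rem}

\begin{rem}\label{dual}
The class $k=1$, $e=0$ of Case 4 has a concrete representative. The smash product of
$U(\g)$ with the dual Yangian \cite{W} is a graded quantization of the structure given
by $uv\Omega/(v-u)$. Being graded, it is isomorphic to its image under
$\hbar\mapsto\lambda\hbar$ for every $\lambda\in\C^*$. This substitution replaces the
invariant $e(\hbar)$ by $\lambda^2e(\lambda\hbar)$, and therefore $e=0$.
\end{rem}

\end{document}
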